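\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\dd{\mathrm d}
\def\En{\mathcal E}
\def\BB{\mathcal B}
\def\FF{\mathcal F}
\def\XX{\mathcal X}
\def\RR{\mathcal R}
\def\II{\mathcal I}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Stability of emergent photons in a quantum spin system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Emergent photons are expected to remain massless when the microscopic Hamiltonian is perturbed, even if the perturbation violates gauge invariance. We prove this for a finite range Hamiltonian on the cubic lattice with finitely many states per edge. The perturbation can be any sufficiently weak local interaction that respects charge conjugation and time reversal. It need not be gauge invariant, translation invariant, or of a definite sign. At every nonzero momentum the magnetic response is carried, up to a small relative error, by two transverse polarizations with energy close to that of the free lattice photon, uniformly in the volume. In particular, there is an open set of gapless interactions that is not protected by any continuous or spatial symmetry. The proof applies a sine-Gordon transformation and Jensen's inequality in two conjugate bases, after a cluster expansion has removed the signs of the perturbation.
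\end{abstract}

\section{Introduction}

A phase of quantum matter should persist under small changes of the Hamiltonian. For gapped phases there are general theorems to this effect \cite{BHM,MZ}. Much less is known when the spectrum is gapless. In spin systems, the standard proofs of gaplessness use a broken continuous symmetry \cite{LPW}, or translation invariance together with an internal symmetry \cite{LSM}. For fermions, the stability of translation invariant Weyl semimetals has been obtained by renormalization group methods \cite{Ma}. Discrete symmetry breaking can be stable in the absence of a gap \cite{YL}, but this does not show that the absence of a gap is itself stable.

Heuristically, three-dimensional spin systems have a gapless phase that needs no such protection. In the Coulomb phase, or $U(1)$ spin liquid, the low energy excitations are the photons of an emergent gauge field \cite{HFB,MS,We}; see \cite{SB} for a review. A perturbation that violates Gauss' law only creates virtual pairs of massive charges, and these should not give the photon a mass. The idea goes back to Foerster, Nielsen and Ninomiya \cite{FNN}. In the Hamiltonian setting it was examined by Hastings and Wen \cite{HW}. They studied the persistence of a dressed gauge invariance by quasi-adiabatic continuation, and explicitly left as a conjecture that small local translation invariant perturbations cannot open a gap.

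The published rigorous results on the Coulomb phase that we know of concern particular Euclidean lattice actions. Guth \cite{Gu} and Fr\"ohlich and Spencer \cite{FS} established the weak coupling phase of $U(1)$ gauge theory in four dimensions; see also \cite{Dr,GS}. The paper \cite{FS} also treats Higgs models, and the intermediate phase of $\Z_N$ gauge theory predicted in \cite{EPS,HWY}. These arguments depend on the form of the action, through an exact duality or correlation inequalities, and do not cover a neighborhood of it in a space of interactions.

\medskip

In this paper we prove a stability theorem of the kind conjectured in \cite{HW}. We fix a finite range Hamiltonian, obtained from a $\Z_N$ gauge theory by imposing Gauss' law only energetically and adding a weak field that breaks gauge invariance. We then add an arbitrary small local perturbation that is invariant under charge conjugation and time reversal. Our main result is that the perturbed system has transverse excitations with linear dispersion, which nearly exhaust the magnetic susceptibility at every nonzero momentum (Theorem~\ref{main}). In the translation invariant case it follows that the infinite system is gapless (Corollary~\ref{gapless}). To our knowledge this is the first proof that an emergent photon survives an open set of perturbations of a spin Hamiltonian. The conjecture without the two discrete symmetries remains open.

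The proof starts from the method used by Giuliani and Theil \cite{GT} to establish positional order in a crystal with dislocations, which in turn develops \cite{FS,KK}. They separate a Gaussian field from a gas of closed defects, split a local self-energy off the interaction, and perform a sine-Gordon transformation and a cluster expansion. The long range forces are then controlled by Jensen's inequality and a quantitative Poincar\'e lemma. This gives a bound in one direction only. We apply it twice, once in the basis that diagonalizes the vector potential and once in the basis that diagonalizes the electric field. The two bounds on the susceptibility go in opposite directions, and they match. Two obstacles have to be removed first. A general perturbation makes the path integral signed, and continuous time replaces the space-time lattice by a random complex. We represent both effects, and the discreteness of the fields, by rare defects of positive weight. The shift of variables in Jensen's inequality is then made to vanish on the defects by a gauge transformation.

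\medskip

The paper is organized as follows. Sect.~\ref{sec.model} defines the model and its symmetries, and Sect.~\ref{sec.results} states the results. Sect.~\ref{sec.tools} contains two tools, on discrete Gaussian measures and on discrete forms. Theorem~\ref{main} is proved in Sect.~\ref{sec.proof}. The cluster expansion and a variational estimate are in the appendices.

\section{The model}\label{sec.model}

Let $\Lambda=(\Z/L\Z)^3$, $L\ge3$, with vertices $x$, edges $e$ and plaquettes $p$, each with a fixed orientation. We write $\dd$ for the discrete exterior derivative and $\dd^*$ for its adjoint in $\ell^2$. Each edge carries a copy of $\mathbb C^N$. The Hilbert space $\mathcal H$ has two orthonormal product bases, labelled by $\Z_N$-valued functions on the edges:
$$|A\rangle\qquad\text{and}\qquad |E\rangle=N^{-3L^3/2}\sum_A e^{2\pi i\langle E,A\rangle/N}|A\rangle .$$
We call them the $A$ basis and the $E$ basis. They define $\Z_N$-valued observables $A_e$, $B_p=(\dd A)_p$ and $E_e$. For an integer valued $a$,
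\begin{equation}\label{shifts}
e^{-2\pi i\langle a,E\rangle/N}|A\rangle=|A+a\rangle,\qquad e^{2\pi i\langle a,A\rangle/N}|E\rangle=|E+a\rangle .
\end{equation}
Set
$$\rho=N^{1/3},\qquad \sigma=\frac{N}{2\pi\rho},\qquad c=\frac\rho\sigma=2\pi N^{-1/3}.$$
For $b\in\Z_N$ and $y\in\mathbb C$, let
$$g_y(b)=\mathcal N\sum_{n\equiv b \bmod N}e^{-n^2/2\sigma^2+yn/\sigma},\qquad g=g_0,$$
where $\mathcal N\le1$ is fixed by $g(0)=1$. Let $q$ be the probability distribution on $\Z$ proportional to $e^{-m^2/2\rho^2}$. Poisson summation gives
\begin{equation}\label{poisson}
g_{iy}(b)=\sum_{m\in\Z}q(m)\,e^{ym/\rho-y^2/2}\,e^{2\pi imb/N}.
\end{equation}
Thus $0<g\le1$. Since $|g_{iy}(0)|\le1$ for real $y$, we also have
\begin{equation}\label{subg}
\sum_m q(m)e^{ym/\rho}\le e^{y^2/2},\qquad \sum_mq(m)m^2\le\rho^2 .
\end{equation}
Let $P_x$ be the projection onto $(\dd^*E)_x=0$ in $\Z_N$. The Hamiltonian is $H=H_0+V$, where
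\begin{equation}\label{H0}
H_0=-\sum_eg(E_e)-\sum_pg(B_p)-N\sum_xP_x-h\sum_e\cos^2(\pi A_e/N),\qquad h>0 .
\end{equation}
The first two sums form a $\Z_N$ gauge Hamiltonian of Villain type. The third is the energy cost of electric charges. The last creates charges and lets them hop; it is the analogue of the gauge violating term in the rotor model of \cite{HW}. No constraint is imposed on the states.

The perturbation is $V=\sum_YV_Y$. The sum runs over nonempty connected sets of edges, and $V_Y$ is self-adjoint and acts on the edges in $Y$. We say that $V$ is \emph{$\varepsilon$-small} if
\begin{equation}\label{small}
\sup_e\sum_{Y\ni e}\varepsilon^{-|Y|}\|V_Y\|\le1 .
\end{equation}
For any given range, all sufficiently weak interactions of that range are $\varepsilon$-small, uniformly in $L$.

\subsection{Symmetries of the model}

The Hamiltonian $H_0$ is invariant under two involutions:
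\begin{enumerate}
\item charge conjugation, the unitary $\mathcal C|A\rangle=|-A\rangle$;
\item time reversal, the complex conjugation $\mathcal K$ in the $A$ basis.
\end{enumerate}
We say that $V$ is \emph{symmetric} if every $V_Y$ commutes with $\mathcal C$ and $\mathcal K$. Since $\mathcal{CK}$ is complex conjugation in the $E$ basis, this means that $V_Y$ has real entries in both bases. The signs of the entries are arbitrary.

These symmetries do not by themselves prevent a gap. For instance, the last sum in \eqref{H0} alone is symmetric, and has a unique gapped product ground state.

\section{Main results: Photons and absence of a gap}\label{sec.results}

For $k\in(2\pi/L)\Lambda$, $k\ne0$, let $\FF_k$ be the three-dimensional space of complex functions on plaquettes that are multiplied by $e^{ik\cdot x}$ under translation by $x$. On $\FF_k$,
$$\dd\dd^*+\dd^*\dd=|\hat k|^2,\qquad |\hat k|^2:=\sum_{i=1}^34\sin^2(k_i/2).$$
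The Hodge decomposition splits $\FF_k$ into the \emph{transverse} forms, with $\dd f=0$, and the \emph{longitudinal} ones, with $\dd^*f=0$. These subspaces have dimensions two and one. Expanding $g$ to second order at $0$ suggests the dispersion relation
$$\omega_k=c\,|\hat k| .$$
The observable of interest is the local magnetic field
$$O_p=\partial_yg_y(B_p)\big|_{y=0},\qquad O(f)=\sum_pf_pO_p .$$
Note that $O_p\approx B_p/\sigma$ for $|B_p|\ll\sigma$. We write $\En(H)$ for the lowest eigenvalue of $H$. If the ground state $\Omega$ is unique, it is an eigenvector of $\mathcal C$, and so $\langle\Omega,O_p\Omega\rangle=0$. We then let $\mu_f$ be the spectral measure of $H-\En(H)$ in the vector $O(f)\Omega$, and set
$$m_f(d\omega)=\frac2\omega\,\mu_f(d\omega),\qquad\omega>0 .$$
The total mass of $m_f$ is the static susceptibility of $O(f)$.

\begin{thm}\label{main}
For every $\delta\in(0,1/4]$ there is $N_0$ with the following property. For $N\ge N_0$ and $0<h\le e^{-N}$ there is $\varepsilon=\varepsilon(N,h)>0$ such that, for all $L\ge3$ and all symmetric $\varepsilon$-small $V$, the ground state of $H_0+V$ is unique. Moreover, for every $k\neq0$ and every $f\in\FF_k$ with $\|f\|=1$:
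\begin{enumerate}
\item if $f$ is longitudinal, then $m_f((0,\infty))\le\delta$;
\item if $f$ is transverse and $\Delta_k=[(1-\delta)\omega_k,(1+\delta)\omega_k]$, then
$$|m_f((0,\infty))-1|\le\delta,\qquad m_f((0,\infty)\setminus\Delta_k)\le\delta .$$
\end{enumerate}
\end{thm}

The point of the theorem is that $\varepsilon$ does not depend on $k$ or $L$. The energy $\omega_k$ can be arbitrarily small compared with the local strength of $V$, so that ordinary perturbation theory is not available. Both statements are characteristic of a Coulomb phase. A photon mass would violate the second as $k\to0$, and screening by magnetic monopoles would violate the first.

Theorem~\ref{main} follows from Theorem~\ref{response} below, which computes the response at imaginary frequencies with an explicit error. Three space dimensions are essential. We use that the shifts of variables in both bases are $1$-forms on space-time, which a gauge transformation can remove from a sparse set. In two space dimensions one of them is a $0$-form, and the photon is expected to be massive.

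The result differs from the conjecture of \cite{HW} in several respects. The local dimension is finite, and translation invariance is not required. On the other hand, the two discrete symmetries are required, and the neighborhood is centered at a point with $h>0$ rather than at an exactly gauge invariant Hamiltonian. The value of $\varepsilon$ that we obtain is very small. We do not claim that the photon is a sharp particle.

\begin{cor}\label{gapless}
Under the assumptions of Theorem~\ref{main}, $H-\En(H)$ has at least two eigenvalues in $\Delta_k$, counted with multiplicity, for every $k\ne0$. If $V$ comes from a translation invariant finite range interaction on $\Z^3$, then every weak limit of the ground states as $L\to\infty$ is gapless: the spectrum of its GNS Hamiltonian meets $(0,u)$ for every $u>0$.
\end{cor}

\begin{proof}
The map $f\mapsto\mathbf 1_{\Delta_k}(H-\En(H))O(f)\Omega$ is injective on the transverse forms in $\FF_k$. This proves the first statement.

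For the second, take $u<c$ and a smooth $\chi\ge0$ with compact support in $(0,u)$, such that $\chi=1$ on $[u/8,3u/4]$. For large $L$, a positive fraction of the momenta have $\omega_k\in[u/4,u/2]$. For these momenta and normalized transverse $f$, the theorem gives $\int\chi\,d\mu_f\ge\mu_f(\Delta_k)\ge 3u/64$. By Parseval's identity and translation invariance,
$$\sum_{p\text{ based at }0}\langle O_p\Omega,\chi(H-\En(H))O_p\Omega\rangle$$
is bounded below by a positive constant independent of $L$. Each term is the integral of $\langle\Omega,O_pe^{itH}O_pe^{-itH}\Omega\rangle$ against a Schwartz function of $t$. For finite range interactions the finite volume dynamics of a local observable converges in norm \cite[Sect.~6.2.1]{BR}. Hence the lower bound passes to the limit.
\end{proof}

\section{Discrete Gaussians and discrete forms}\label{sec.tools}

\subsection{A lower bound on the variance}

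The next proposition is our version of the sine-Gordon and Jensen steps in \cite[Sect.~5.2]{GT} and \cite{KK}. The expansion is replaced by a decomposition with positive weights, in the spirit of \cite{ES}, because we shall need it on an irregular complex.

\begin{prop}\label{jensen}
Let $\II$ be a finite set and $M:\R^\II\to\R^n$ a linear map such that $M\Z^\II$ is discrete. Suppose that $s\ge1$ and $s\|M\|^2\le\vartheta<1$. Let $b\in\R^n$, and let $\Phi$ be distributed on $b+M\Z^\II$ with weight $e^{-|\Phi|^2/2}$. There is a random set $\RR\subset\II$, with
\begin{equation}\label{rigid}
\P(\RR\supset S)\le(6e^{-2\pi^2s})^{|S|}\qquad\text{for all }S\subset\II,
\end{equation}
such that, for every $\varphi\in\R^n$ and every choice of vectors $x^\RR\in\R^\II$ vanishing on $\RR$,
\begin{equation}\label{varbound}
\Var\langle\varphi,\Phi\rangle\ge|\varphi|^2-(1-\vartheta)^{-1}\,\E|\varphi-Mx^\RR|^2 .
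\end{equation}
\end{prop}

\begin{proof}
Assume first that $M$ is injective. Let $\mathcal Z(b)=\sum_{x\in\Z^\II}e^{-|Mx+b|^2/2}$ and $Q=(1-sMM^T)^{-1}$. The convolution of $e^{-\langle\cdot,Q\cdot\rangle/2}$ with the centered Gaussian measure of covariance $sMM^T$ is proportional to $e^{-|\cdot|^2/2}$. Therefore, up to a factor independent of $b$,
$$\mathcal Z(b)=\int_{\R^\II}da\;e^{-\frac12\langle Ma+b,\,Q(Ma+b)\rangle}\prod_{i\in\II}\Theta(a_i),$$
where
$$\Theta(a)=\sum_{x\in\Z}\frac{e^{-(x-a)^2/2s}}{\sqrt{2\pi s}}=1+2\sum_{j\ge1}e^{-2\pi^2sj^2}\cos2\pi ja .$$
With $z=3e^{-2\pi^2s}$ we have $|\Theta-1|\le z$. Write $\Theta=(1-z)+(\Theta-1+z)$, expand the product, and let $\RR$ be the set of indices at which the second summand is chosen. This defines a probability measure on pairs $(a,\RR)$. Given $a$, the indices belong to $\RR$ independently, with probability at most $2z$. This gives \eqref{rigid}.

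In the term $\RR$ of $\mathcal Z(b+t\varphi)$, change variables by $a\mapsto a-tx^\RR$. The factors indexed by $\RR$ do not change, and the others are constant. With $w=\varphi-Mx^\RR$, Jensen's inequality gives
$$\log\frac{\mathcal Z(b+t\varphi)}{\mathcal Z(b)}\ge-t\,\E\langle w,Q(Ma+b)\rangle-\frac{t^2}2\E\langle w,Qw\rangle .$$
The left side equals $-t^2|\varphi|^2/2+\log\E e^{-t\langle\varphi,\Phi\rangle}$. Add the inequalities for $t$ and $-t$, divide by $t^2$ and let $t\to0$. Since $\|Q\|\le(1-\vartheta)^{-1}$, we obtain \eqref{varbound}.

In general, apply this result to the injective map $x\mapsto(Mx,\zeta x)$, the vectors $(b,0)$, $(\varphi,0)$, and $\vartheta+s\zeta^2$ in place of $\vartheta$. Let $\mathcal L=\Z^\II\cap\ker M$. The weight of the point $b+Mx_0$ is now multiplied by
$$\sum_{x\in x_0+\mathcal L}e^{-\zeta^2|x|^2/2}\Big/\sum_{x\in\mathcal L}e^{-\zeta^2|x|^2/2}.$$
This ratio is at most $1$ by Poisson summation, and at least $e^{-\zeta^2|x_0|^2/2}$ by the symmetry of $\mathcal L$. Thus the variances converge as $\zeta\to0$. Along a subsequence the laws of $\RR$ converge too, and the claim follows.
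\end{proof}

For complex $\varphi$ and $x^\RR$ we add the inequalities for the real and imaginary parts, using the same law of $\RR$.

\subsection{Forms that vanish on a given set}

Consider the four-dimensional torus $(\Z/L\Z)^3\times\Z/J\Z$, with $J\ge L$. We call its edges \emph{links}, and denote its exterior derivative by $\mathbf d$. For a set of links $\BB$, let $\BB_\ell$ be the connected component of $\ell$ in $\BB$, with $\BB_\ell=\emptyset$ if $\ell\notin\BB$. The following plays the role of the Poincar\'e lemma in \cite{GT,KK}.

\begin{prop}\label{clean}
Let $a$ be a complex $1$-form with $\|\mathbf da\|_\infty\le\Gamma$ and $\|a\|_\infty\le L\Gamma$. For every $\BB$ there are $1$-forms $\tilde a$ and $b$ such that
$$\tilde a=0\ \text{ on }\BB,\qquad \mathbf d\tilde a=\mathbf da-\mathbf db,\qquad |b_\ell|\le|\BB_\ell|^2\,\Gamma\ \text{ for all }\ell .$$
\end{prop}

\begin{proof}
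Choose a spanning tree in each component of $\BB$, and a function $\chi$ on the vertices such that $\mathbf d\chi=a$ on these trees. Set $b=\mathbf 1_\BB(a-\mathbf d\chi)$ and $\tilde a=a-\mathbf d\chi-b$. A nonzero value $b_\ell$ is the sum of $a$ along a cycle of length $n\le|\BB_\ell|$. If $n<L$, the cycle lifts to a closed path in $\Z^4$, and it is contracted by at most $n^2$ exchanges of consecutive steps. Each exchange changes the sum by at most $\Gamma$. If $n\ge L$, the sum is at most $nL\Gamma\le n^2\Gamma$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec.proof}

From now on $N$ is larger than an absolute constant, and
$$\tau=N^{1/6},\qquad\kappa=N^{-1/20},\qquad\eta=N^{-1/7}.$$
The letter $C$, and the constants implicit in $O(\cdot)$, denote absolute constants. We prove the following more precise statement.

\begin{thm}\label{response}
For $0<h\le e^{-N}$ there is $\varepsilon>0$ such that, for all $L\ge3$ and all symmetric $\varepsilon$-small $V$, the ground state is unique and the following holds for $k\ne0$ and normalized $f\in\FF_k$. If $f$ is longitudinal, then $m_f((0,\infty))\le C\kappa$. If $f$ is transverse, then
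\begin{equation}\label{resp}
\Big|\int\frac{\omega^2}{\omega^2+\nu^2}\,m_f(d\omega)-\frac{\omega_k^2}{\omega_k^2+\nu^2}\Big|\le C\kappa,\qquad0\le\nu\le2\omega_k .
\end{equation}
\end{thm}

To deduce Theorem~\ref{main}, put $x=\omega^2/\omega_k^2$ and note that
$$\frac{(x-1)^2}{(x+1)(x+4)}=\frac14-\frac43\,\frac x{x+1}+\frac{25}{12}\,\frac x{x+4}.$$
By \eqref{resp} with $\nu=0,\omega_k,2\omega_k$, the integral of this function against $m_f$ is $\frac14-\frac23+\frac5{12}+O(\kappa)=O(\kappa)$. The function is nonnegative, and at least $\delta^2/C$ for $\omega\notin\Delta_k$. Hence the mass of $m_f$ outside $\Delta_k$ is at most $C\kappa/\delta^2$, while its total mass is $1+O(\kappa)$. It suffices to take $N$ large. The rest of the section proves Theorem~\ref{response}.

\subsection{Two representations with positive weights}\label{sec.rep}

Let $\beta=J\tau$, where $J$ is an integer with $J\ge\max\{L,\log\dim\mathcal H\}$. Imaginary time is periodic with period $\beta$, and $[j\tau,(j+1)\tau)$ is called \emph{slab} $j$. Given a bounded source $\varphi_p(t)$, replace $g(B_p)$ in $H$ by $g_{\varphi_p(t)}(B_p)$, and let $Z(\varphi)$ be the trace of the resulting time ordered exponential. Thus $Z:=Z(0)=\Tr e^{-\beta H}$. For real $\varphi$ define
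$$\XX(\varphi)=Z^{-1}\,\partial_\zeta^2Z(\zeta\varphi)\big|_{\zeta=0},$$
and for complex $\varphi$ set $\XX(\varphi)=\XX(\mathrm{Re}\,\varphi)+\XX(\mathrm{Im}\,\varphi)$.

Write $H_0=-\sum_Gr_GG$. The \emph{terms} $G$ are $g(E_e)$, $g(B_p)$, $P_x$ and $\cos^2(\pi A_e/N)$. We call them of type E, B, P and W; their \emph{rates} $r_G$ are $1,1,N$ and $h$. Each term has norm one.

Suppose first that $V=0$. We expand the exponential in the terms, as in the Poisson representations of quantum spin systems \cite{AN}. In either basis, $Z$ becomes an integral over \emph{histories}. A history consists of finitely many \emph{events} $(G,t)$, integrated with the measure $r_G\,dt$, of their labels, and of a periodic piecewise constant trajectory $A(t)$ or $E(t)$. By \eqref{shifts} and \eqref{poisson}, the rules are as follows.

\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|l|l}
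 & $A$ basis & $E$ basis\\\hline
E & jump by $m\delta_e$, weight $q(m)$ & label $n\equiv E_e(t)$, weight $\mathcal Ne^{-n^2/2\sigma^2}$\\
B & label $n\equiv B_p(t)$, weight $\mathcal Ne^{-n^2/2\sigma^2}$ & jump by $m\,\dd^*\delta_p$, weight $q(m)$\\
P & jump by $l\,\dd\delta_x$, weight $1/N$ & weight $\mathbf 1[(\dd^*E(t))_x=0]$\\
W & weight $\cos^2(\pi A_e(t)/N)$ & jump by $0,\pm\delta_e$, weights $\frac12,\frac14,\frac14$
\end{tabular}
\end{center}

Here $m,n\in\Z$ and $l\in\Z_N$ are part of the history. We call the events with a label $m$ \emph{jump events}, and those with a label $n$ \emph{value events}. Let $\Phi$ be the vector indexed by these events, with entries $m/\rho$ and $n/\sigma$ respectively. Together they contribute a constant times $e^{-|\Phi|^2/2}$ to the weight.

We regard a source as a vector with the same index set, equal to $\varphi_p(t)$ at the event $(g(B_p),t)$ and to zero at the events of type E. A real source $\varphi$ multiplies the weight in the $A$ basis by $e^{\langle\varphi,\Phi\rangle}$. By \eqref{poisson}, the source $i\varphi$ multiplies the weight in the $E$ basis by $e^{\langle\varphi,\Phi\rangle-|\varphi|^2/2}$.

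We now include $V$. It is useful to allow other rates, which we call \emph{admissible} if they are constant on each slab and belong to $[\frac12,2]$ for types E and B, to $\{0,N\}$ for type P, and to $[h,1]$ for type W. We say that events of type P in the $A$ basis, and of type B in the $E$ basis, are \emph{recorded}. Cut each slab into intervals $I$ of length $\tau_0$. The \emph{data} of $I$ are the configurations at its two endpoints and the recorded events in $I$, with their labels. Expand the propagator of $H$ over $I$ in the recorded terms only, and let $\mathcal W_V$ be the resulting weight of given data. Then $\mathcal W_0$ is the total weight of the histories on $I$ with these data.

\begin{prop}\label{pos}
There are $\tau_0>0$, with $\tau/\tau_0$ an integer, and $\varepsilon>0$, depending only on $N$ and $h$, with the following property. For every symmetric $\varepsilon$-small $V$ there are numbers $u_Y\ge0$, indexed by connected sets of edges, with
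\begin{equation}\label{usum}
\sup_e\sum_{Y\ni e}u_Ye^{N|Y|}\le\tau_0e^{-N},
\end{equation}
such that, in either basis, for all admissible rates, all complex sources with $\|\varphi\|_\infty\le1$ and all data of an interval $I$,
$$\mathcal W_V=\mathcal W_0\exp\sum_YU_{Y,I},\qquad|U_{Y,I}|\le u_Y .$$
The function $U_{Y,I}$ depends only on the endpoint values in $Y$, and on the recorded events, rates and sources in $I$ of the terms whose support meets $Y$. In the $A$ basis it is analytic in the source and real for real sources. In the $E$ basis it is real and independent of the source.
\end{prop}

The proof is in Appendix~\ref{app.CE}. In the absence of a source, $\mathcal W_0>0$, because the one-edge terms connect any two configurations. Hence, for any constant admissible rates, $e^{-\tau_0H}$ has strictly positive entries in both bases. By the Perron--Frobenius theorem, the ground state is unique and, up to a phase, positive in each basis.

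Proposition~\ref{pos} also shows that $Z(\varphi)$ is the integral over the histories of $H_0$ with the additional factor $\prod_{Y,I}e^{U_{Y,I}}$. For $u_Y>0$ write
$$e^{U_{Y,I}}=e^{-2u_Y}(1+F_{Y,I}),\qquad F_{Y,I}=e^{2u_Y+U_{Y,I}}-1 .$$
Expand the product, and call $(Y,I)$ a \emph{mark} if $F_{Y,I}$ is chosen. At zero source $u_Y\le F_{Y,I}\le4u_Y$. We obtain probability measures $\P^A$ and $\P^E$ on marked histories. Given the history, the marks are independent, and $(Y,I)$ is present with probability at most $4u_Y$.

Let $\varphi$ be real with $\|\varphi\|_\infty\le L^{-3/2}$. In the $A$ basis consider $F_{Y,I}$ as a function of $\zeta$, for the source $\zeta\varphi$. For $|\zeta|\le L^{3/2}$ we have $|F_{Y,I}-2u_Y|\le3u_Y/2$. Cauchy's estimate gives $|\partial^2_\zeta\log F_{Y,I}|\le CL^{-3}$ at $\zeta=0$. By \eqref{usum}, the expected number of marks is at most $C\beta L^3e^{-N}$. Differentiating $Z(\zeta\varphi)$ twice, we find
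\begin{equation}\label{XA}
\XX(\varphi)\ge\E^A\Big(\langle\varphi,\Phi\rangle+\sum_{\text{marks}}\partial_\zeta\log F_{Y,I}\big|_{\zeta=0}\Big)^2-C\beta e^{-N}.
\end{equation}
Differentiating $Z(i\zeta\varphi)$ twice in the $E$ basis, we find instead
\begin{equation}\label{XE}
\XX(\varphi)=\E^E|\varphi|^2-\E^E\langle\varphi,\Phi\rangle^2 .
\end{equation}
Lower bounds on the variance of $\langle\varphi,\Phi\rangle$ in the two bases will therefore bound $\XX$ from both sides.

\subsection{Defects are rare}

In this subsection and the next, $\P$ denotes either $\P^A$ or $\P^E$. We need the following estimate, which is proved in Appendix~\ref{app.var}, after decreasing $\varepsilon$ if necessary.

\begin{lem}\label{energy}
If $S$ is a set of terms, all of type E or all of type B, and $0\le t\le\frac12$, then
$$\En\Big(H+t\sum_{G\in S}G\Big)\ge\En(H)+(t-\eta)|S| .$$
If $S$ is a set of terms of type P, then $\En(H+N\sum_{G\in S}G)\ge\En(H)+|S|$.
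\end{lem}

A \emph{cell} is a pair $(G,j)$, and $n(G,j)$ is the number of events of $G$ in slab $j$. Let $S$ be a set of cells of one type, and $n_S$ the total number of their events. Inserting $e^{\theta n_S}$ multiplies the corresponding rates by $e^\theta$. Suppose that the new rates are admissible, and let
$$H_j=H-(e^\theta-1)\sum_{G:(G,j)\in S}r_GG .$$
By \eqref{usum}, the change of rates alters $\sum U_{Y,I}$ by at most $12\tau e^{-N}|S|\le|S|$. Thus, by H\"older's inequality for traces,
$$\E e^{\theta n_S}\le\frac{e^{|S|}}Z\Tr\prod_je^{-\tau H_j}\le e^{|S|}\prod_j\Big(\frac{\Tr e^{-\beta H_j}}{\Tr e^{-\beta H}}\Big)^{1/J}.$$
At most $|S|$ factors differ from $1$, and $(\dim\mathcal H)^{1/J}\le e$. We conclude that
\begin{equation}\label{expmom}
\E e^{\theta n_S}\le e^{2|S|}\exp\Big\{-\tau\sum_j\big(\En(H_j)-\En(H)\big)\Big\}.
\end{equation}

We call a \emph{defect} any mark, any cell of type E or B with $|n-\tau|>\kappa\tau$, any cell of type P with $n=0$, and any cell of type W with $n\ge1$. Combine \eqref{expmom} with Markov's inequality. For $\theta<0$ use Lemma~\ref{energy}, and for $\theta>0$ use $\|G\|=1$. The probability that all the cells in $S$ satisfy the stated condition is then at most $z^{|S|}$, with the following $z$:
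$$\begin{array}{lll}
\text{E or B, }n<(1-\kappa)\tau:&\quad\theta=-\kappa,&\quad z=e^{2-\tau(\kappa^2/2-\eta)};\\[2pt]
\text{E or B, }n>(1+\kappa)\tau:&\quad\theta=\kappa/2,&\quad z=e^{2-\tau\kappa^2/4};\\[2pt]
\text{P, }n=0:&\quad\theta=-\infty,&\quad z=e^{2-\tau};\\[2pt]
\text{W, }n\ge1:&\quad e^\theta=1/(h\tau),&\quad z=e^3h\tau .
\end{array}$$
In every case
\begin{equation}\label{zbound}
z\le\exp(-N^{1/15}/5).
\end{equation}
For a single cell of type E or B, \eqref{expmom} also gives $\E e^{n/\tau}\le e^4$. Together with \eqref{zbound}, this implies
\begin{equation}\label{counts}
\E n=\tau(1+O(\kappa)),\qquad\E n^2\le C\tau^2 .
\end{equation}

\subsection{Local moves and the variance of $\Phi$}

We treat the two bases together. In the $A$ basis let $\Lambda'=\Lambda$ and $D=\dd$. In the $E$ basis let $\Lambda'$ be the dual lattice, whose vertices, edges and plaquettes are the cubes, plaquettes and edges of $\Lambda$; its exterior derivative is $D=\dd^*$. In both cases jump events sit on the edges of $\Lambda'$ and value events on its plaquettes. In this subsection $x,e,p$ refer to $\Lambda'$.

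The space-time lattice is $\Lambda'\times\Z/J\Z$. It has spatial links $(e,j)$, at time $j\tau$, and temporal links $(x,j)$, which cross slab $j$. A link is \emph{good} if no defect lies within distance $5$ of it, with time measured in units of $\tau$. Let $t_{e,j}$ be the time of the first jump event on $e$ in slab $j$. In the $A$ basis let $t_{x,j}$ be the time of the first event of $P_x$ in slab $j$. In the $E$ basis let $t_{x,j}=(j+1)\tau$. Near a good link all these times exist.

A \emph{move} is one of the following integer valued step functions $\alpha(t)$ on the edges of $\Lambda'$:
\begin{enumerate}
\item $\alpha(t)=\delta_e$ between two consecutive jump events on $e$, and $\alpha(t)=0$ at other times;
\item $\alpha_e(t)=(D\delta_x)_e\big(\mathbf 1[t>t_{x,j}]-\mathbf 1[t>t_{e,j}]\big)$ in slab $j$, and $\alpha(t)=0$ at other times.
\end{enumerate}
To a good spatial link $(e,j)$ we assign the moves of the first kind on $e$ that are contained in slabs $j-1$ and $j$. To a good temporal link $(x,j)$ we assign the move of the second kind, and the moves of the first kind in slab $j$ on the edges incident to $x$. Let $\II$ be the disjoint union of these families. Each has at most $C\tau$ elements.

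A move acts on a history by adding $\alpha(t)$ to $A(t)$, or $\dd^*\alpha(t)$ to $E(t)$. The label of a jump event on $e$ changes by the jump of $\alpha_e$, and that of a value event on $p$ by $(D\alpha(t))_p$. A move of the second kind also jumps by $D\delta_x$ at time $t_{x,j}$. In the $A$ basis this is absorbed by the label $l$ of the event of type P. In the $E$ basis it has no effect on $E(t)$, since $\dd^*\dd^*=0$. For the same reason, moves preserve $\dd^*E(t)$.

Keeping the event times and the marks fixed, we obtain an action of $\Z^\II$ on marked histories. It translates $\Phi$ by $M\Z^\II$, where the columns of $M$ are the changes of $\Phi$ under the moves. No move comes near a mark or an event of type W. Hence every $F_{Y,I}$ that is present is constant on an orbit, for any source, and the weight on an orbit is proportional to $e^{-|\Phi|^2/2}$. Because the action is by translations, all values of $\Phi$ on an orbit are attained the same finite number of times. Therefore, conditionally on the orbit, $\Phi$ has the law in Proposition~\ref{jensen}.

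The entries of $M$ are bounded by $C/\rho$. Each column has at most $C\tau$ nonzero entries, and each row at most $C$. Thus $\|M\|^2\le C\tau/\rho^2$, and Proposition~\ref{jensen} applies with $s=N^{1/6}$ and $\vartheta=CN^{-1/3}$. We include the random set $\RR$ in the probability space. Let $\BB$ be the set of links that are not good, or whose family meets $\RR$.

\begin{lem}\label{perc}
For every set of links $S$, $\P(S\subset\BB)\le z_*^{|S|}$, where $z_*=\exp(-N^{1/16})$.
\end{lem}

\begin{proof}
A link belongs to $\BB$ for one of eight reasons: six kinds of defective cells, marks, and $\RR$. If $S\subset\BB$, one reason applies to at least $|S|/8$ links of $S$.

For a kind of defective cell, this requires at least $|S|/C$ distinct such cells among the at most $C|S|$ cells near $S$. By \eqref{zbound}, the probability is at most $2^{C|S|}z^{|S|/C}$.

For $\RR$, \eqref{rigid} and a union bound give $2^{|S|}(C\tau e^{-2\pi^2s})^{|S|/8}$.

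For marks, the sum $\Sigma$ of $|Y|$ over the marks within distance $5$ of $S$ must be at least $|S|/C$. By conditional independence and \eqref{usum}, $\E e^{N\Sigma}\le\exp(C\tau e^{-N}|S|)$. The probability is therefore at most $e^{|S|-N|S|/C}$.

For large $N$ the sum of these bounds is at most $z_*^{|S|}$.
\end{proof}

Let $a$ be a complex $1$-form on space-time. Denote its spatial part at time $j$ by $a(j)$, and its temporal part by $a_0(j)$. The components of $K=\mathbf da$ are
$$K_p(j)=(Da(j))_p,\qquad K_e(j)=\big(a(j+1)-a(j)-Da_0(j)\big)_e .$$
Let $v^0$ be the vector equal to $K_e(j)/(\rho\tau)$ at the jump events on $e$ in slab $j$, and to $K_p(j)/\sigma$ at the value events on $p$ in slab $j$.

\begin{prop}\label{variance}
Suppose that $a$ is deterministic and
\begin{equation}\label{abounds}
|K_p(j)|\le\sigma L^{-3/2},\qquad|K_e(j)|\le\tau\rho L^{-3/2},\qquad\|a\|_\infty\le\sigma L^{-1/2}.
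\end{equation}
Then, for every complex source with $\|\varphi\|_\infty\le L^{-3/2}$,
$$\E\Var\big(\langle\varphi,\Phi\rangle\,\big|\,\mathrm{orbit}\big)\ge\E|\varphi|^2-\E|\varphi-v^0|^2-C\kappa\beta .$$
\end{prop}

\begin{proof}
Since $\tau\rho\le\sigma$, Proposition~\ref{clean} applies with $\Gamma=\sigma L^{-3/2}$. Let $\tilde a$ be the resulting form, which vanishes on $\BB$, and let $\tilde K=\mathbf d\tilde a$. For $t$ in slab $j$, let $\gamma_e(t)\in[0,1]$ be the fraction of the jump events on $e$ in that slab that occur before $t$. If there are none, set $\gamma_e=0$; in that case $\tilde K_e(j)=0$. Define
$$\alpha_e(t)=\tilde a_e(j)+\gamma_e(t)\tilde K_e(j)+\sum_x\tilde a_0(x,j)\,(D\delta_x)_e\,\mathbf 1[t>t_{x,j}].$$
This expression is linear in $\tilde a$. For the indicator of a good spatial link $(e,j)$, it equals $\gamma_e\delta_e$ in slab $j-1$ and $(1-\gamma_e)\delta_e$ in slab $j$. For the indicator of a good temporal link $(x,j)$, it equals the move of the second kind plus $(D\delta_x)_e(\mathbf 1[t>t_{e,j}]-\gamma_e(t))$. In both cases it is a linear combination of the moves assigned to that link. Hence the change of $\Phi$ produced by $\alpha$ is of the form $v=Mx^\RR$, with $x^\RR$ vanishing on $\RR$. Explicitly,
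$$v=\frac{\tilde K_e(j)}{\rho\,n}\ \text{ at a jump event},\qquad v=\frac{\tilde K_p(j)+\sum_{e\in\partial p}\pm\gamma_e(t)\tilde K_e(j)}\sigma\ \text{ at a value event},$$
where $n$ is the number of events in the cell.

Consider a cell of type E or B with no link of $\BB$ within distance $2$. There $\tilde K=K$ and $|n-\tau|\le\kappa\tau$. By \eqref{abounds}, at each of its events
$$|v-v^0|\le C(\kappa+c\tau)L^{-3/2}\le C\kappa L^{-3/2}.$$
For any other cell, Proposition~\ref{clean} gives
$$|v-v^0|\le Cc^{-1}L^{-3/2}\sum_\ell|\BB_\ell|^2,$$
where $\ell$ runs over the links within distance $2$. There are at most $C^n$ connected sets of $n$ links containing $\ell$. By Lemma~\ref{perc}, $\P(|\BB_\ell|\ge n)\le(Cz_*)^n$, and so $\E|\BB_\ell|^8\le Cz_*$. We sum over the $6L^3J$ cells, using \eqref{counts} and the Cauchy--Schwarz inequality:
$$\E|v-v^0|^2\le C\beta\big(\kappa^2+c^{-2}z_*^{1/2}\big)\le C\kappa^2\beta .$$
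Also $\E|\varphi-v^0|^2\le C\beta$. The claim follows by averaging \eqref{varbound} over the orbits.
\end{proof}

\subsection{The magnetic response (proof of Theorem~\ref{response})}

Let $f\in\FF_k$ with $\|f\|=1$, let $\nu\in(2\pi/\beta)\Z\cap[0,2\omega_k]$, and take
$$\varphi_p(t)=f_pe^{i\nu t},\qquad R=\frac{\omega_k^2}{\omega_k^2+\nu^2}.$$
A plane wave has sup norm at most $L^{-3/2}$ times its $\ell^2$ norm. Moreover, $|\hat k|\ge4/L$, $\nu\omega_k\le\omega_k^2+\nu^2$ and $\nu\tau\le CN^{-1/6}$. The first three facts give \eqref{abounds} for each of the forms $a$ chosen below. The last allows us to replace $e^{i\nu t}$ by $e^{i\nu j\tau}$ in slab $j$, and $e^{i\nu\tau}-1$ by $i\nu\tau$, with relative error $O(\kappa)$. By \eqref{counts}, $\E|\varphi|^2=\beta(1+O(\kappa))$ in both bases.

The sum over marks in \eqref{XA} is constant on orbits. Thus \eqref{XA}, \eqref{XE} and Proposition~\ref{variance} give
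\begin{equation}\label{sandwich}
\beta-\E^A|\varphi-v^0|^2-C\kappa\beta\ \le\ \XX(\varphi)\ \le\ \E^E|\varphi-v^0|^2+C\kappa\beta,
\end{equation}
where the form $a$ may be chosen separately on the two sides.

Suppose that $f$ is transverse, so that $\dd\dd^*f=|\hat k|^2f$ and $\|\dd^*f\|=|\hat k|$. In the $A$ basis choose
$$a_0=0,\qquad a(j)=\sigma R\,|\hat k|^{-2}e^{i\nu j\tau}\,\dd^*f .$$
Up to the errors just described, $v^0=R\varphi$ at the events of type B, while the events of type E contribute $\beta R^2\nu^2/\omega_k^2=\beta R(1-R)$ to $\E^A|v^0|^2$. Hence
$$\beta^{-1}\E^A|\varphi-v^0|^2=(1-R)^2+R(1-R)+O(\kappa)=1-R+O(\kappa).$$
In the $E$ basis choose
$$a_0=0,\qquad a(j)=\frac{-i\rho\nu}{\omega_k^2+\nu^2}\,e^{i\nu j\tau}f .$$
Now $v^0=(1-R)\varphi$ at the events of type B, and the events of type E contribute $\beta\omega_k^2\nu^2/(\omega_k^2+\nu^2)^2=\beta R(1-R)$. Hence
$$\beta^{-1}\E^E|\varphi-v^0|^2=R^2+R(1-R)+O(\kappa)=R+O(\kappa).$$
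The two sides of \eqref{sandwich} match, and
\begin{equation}\label{XT}
\beta^{-1}\XX(\varphi)=R+O(\kappa).
\end{equation}

Suppose next that $f$ is longitudinal and $\nu=0$. In the $E$ basis choose $a(j)=0$ and $a_0(j)=-\tau\rho|\hat k|^{-2}\dd f$. Then $v^0=\varphi$, and \eqref{sandwich} gives
\begin{equation}\label{XL}
\beta^{-1}\XX(\varphi)\le C\kappa .
\end{equation}

It remains to express $\XX$ in terms of $m_f$. Let $g^{(2)}=\partial_y^2g_y|_{y=0}$. Second order perturbation theory, and the reality of $H$ and $O_p$ in the $A$ basis, give
\begin{align*}
\beta^{-1}\XX(\varphi)={}&\frac1Z\sum_p|f_p|^2\Tr\big(e^{-\beta H}g^{(2)}(B_p)\big)\\
&+\frac1Z\int_0^\beta\cos(\nu t)\Tr\big(e^{-(\beta-t)H}O(f)^*e^{-tH}O(f)\big)\,dt .
\end{align*}
Let $J\to\infty$ at fixed $L$, with $\nu$ converging to any given point of $[0,2\omega_k]$. The ground state is unique and $\langle\Omega,O(f)\Omega\rangle=0$. Therefore the second line converges to
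$$\int\frac{2\omega}{\omega^2+\nu^2}\,\mu_f(d\omega)=\int\frac{\omega^2}{\omega^2+\nu^2}\,m_f(d\omega).$$
For the first line, use $xe^{-x}\le1-e^{-x}$ on the term of $g^{(2)}$ with the smallest $|n|$. The other terms have $|n|\ge N/2$, and we get $0\le g^{(2)}\le2(1-g)+Ce^{-\sqrt N}$. Lemma~\ref{energy}, with a single term and $t=\frac12$, implies $\langle\Omega,g(B_p)\Omega\rangle\ge1-2\eta$. The limit of the first line is thus $O(\eta)$. Theorem~\ref{response} now follows from \eqref{XT} and \eqref{XL}.\qed

\appendix

\section{The cluster expansion (proof of Proposition~\ref{pos})}\label{app.CE}

Fix the basis and the data of $I$. The terms that are not recorded fall into three groups:
\begin{enumerate}
\item a one-edge term that is an average of shifts, of type E in the $A$ basis and of type W in the $E$ basis;
\item diagonal terms, of types B and W in the $A$ basis and of types E and P in the $E$ basis;
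\item the operators $V_Y$.
\end{enumerate}
The first group and the recorded shifts define a reference evolution. Up to a scalar factor, it is a product over the edges of random walks on $\Z_N$, interrupted by deterministic shifts. The shifts commute with the walks, and the walks are irreducible, with rates in $[h,2]$. Hence every one-edge transition probability over $I$ is at least $k_*=k_*(N,h,\tau_0)>0$, whatever the recorded events are. This is where $h>0$ is used.

Index the operators of the other two groups by $i$, and denote their supports by $Y_i$. Expand $\mathcal W_V$ in these operators and divide by the reference kernel. A \emph{polymer} is a nonempty set $\Gamma$ of indices that is connected under overlap of supports. Two polymers are compatible if their supports are disjoint. Since the reference evolution is a product, the ratio is the partition function of a gas of compatible polymers. The activity $z(\Gamma)$ collects the contributions in which every $i\in\Gamma$ is inserted at least once, and no other index appears.

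To bound $z(\Gamma)$, replace each diagonal operator by its supremum. Including the rate, this is at most $b_i=CN$, because $|g_y|\le C$ for $|y|\le1$. Replace $V_Y$ by $\|V_Y\|$ times the matrix on $Y$ with all entries equal to one. That matrix is $N^{|Y|}$ times a product of uniform transition kernels. The result factorizes over the edges. After division by the reference kernel, an edge contributes $1$ if no inserted $V_Y$ acts on it, and at most $1/k_*$ otherwise. Setting $b_i=\|V_Y\|(N/k_*)^{|Y|}$ for the operator $V_Y$, and summing over the numbers and times of the insertions, we get
$$|z(\Gamma)|\le\bar z(\Gamma):=\prod_{i\in\Gamma}(e^{\tau_0b_i}-1).$$

Let $\theta=\tau_0e^{-N}$. Put $x_i=(e^{\tau_0b_i}-1)e^{(N+1)|Y_i|}$ for a diagonal operator, and $\theta^{-1}$ times this expression for an operator $V_Y$. Choose first $\tau_0$ small, depending on $N$, and then $\varepsilon$ small, using \eqref{small}, so that
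$$\sup_e\sum_{i:\,Y_i\ni e}2^{|Y_i|}x_i\le1 .$$
Then
\begin{equation}\label{tree}
\sup_e\sum_{\Gamma:\,\supp\Gamma\ni e}\ \prod_{i\in\Gamma}x_i\le1 .
\end{equation}
This follows by induction on the maximal size allowed for $\Gamma$: removing an index $i$ with $Y_i\ni e$ leaves polymers that can be assigned to distinct edges of $Y_i$.

We use the following standard result \cite[Theorem 5.4]{FV}. Suppose that $w\ge0$ satisfies
$$\sum_{\Gamma'\text{ incompatible with }\Gamma}w(\Gamma')e^{|\supp\Gamma'|}\le|\supp\Gamma|\qquad\text{for all }\Gamma .$$
Then, for activities bounded by $w$, the partition function is the exponential of an absolutely convergent sum over clusters of polymers. The absolute values of the clusters that contain a polymer from a given family sum to at most $\sum w(\Gamma)e^{|\supp\Gamma|}$, where $\Gamma$ runs over that family.

By \eqref{tree}, we may take $w(\Gamma)=\bar z(\Gamma)e^{N|\supp\Gamma|}$, multiplied by $\theta^{-1}$ when $\Gamma$ contains an operator of the third group. The clusters without such an operator are those of $\mathcal W_0$. Let $U_{Y,I}$ be the sum of the other clusters whose support is $Y$. Let $u_Y$ be the sum of their absolute values, with $z$ replaced by $\bar z$. The quoted bound, for the family of polymers whose support contains $e$, gives $\sum_{Y\ni e}u_Ye^{N|Y|}\le\theta$. This is \eqref{usum}.

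Locality and analyticity are inherited from the activities. So is reality, because $V$ is symmetric. In the $E$ basis the source enters only through the scalar weights of the recorded events, which cancel in $\mathcal W_V/\mathcal W_0$.\qed

\section{The variational estimate (proof of Lemma~\ref{energy})}\label{app.var}

Let $H'$ be the modified Hamiltonian and $\psi$ its normalized ground state. The rates of $H'$ are admissible, so $\psi$ is positive in each basis, up to a phase. Consequently, every shift of $A$ or of $E$ has nonnegative expectation in $\psi$.

The projection $P_x$ is the average of $N$ shifts of $A$, one of which is the identity. Thus $\langle\psi,P_x\psi\rangle\ge1/N$. Using $\psi$ as a trial state for $H$ proves the second statement.

For the first statement, work in the basis in which the terms in $S$ are diagonal, and denote its labels by $\xi$. Write these terms as $g(b_G)$, where $b_G$ is one of the variables $B_p$ or $E_e$. Let $|b|$ be the distance of $b$ from $0$ in $\Z_N$, and set
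$$\lambda=N^{-1/2},\qquad T(\xi)=\sum_{G\in S}|b_G|,\qquad\phi=\frac{e^{-\lambda T}\psi}{\|e^{-\lambda T}\psi\|}.$$
The projection onto $T=0$ is an average of $N^{|S|}$ shifts in the other basis, one of which is the identity. Hence $\|e^{-\lambda T}\psi\|^2\ge N^{-|S|}$. By Jensen's inequality,
$$e^{2\lambda\langle\phi,T\phi\rangle}\le\langle\phi,e^{2\lambda T}\phi\rangle\le N^{|S|}.$$
By \eqref{poisson} and \eqref{subg}, $1-g(b)\le\min\{1,|b|^2/2\sigma^2\}\le|b|/\sigma$. Therefore
\begin{equation}\label{gain}
\sum_{G\in S}\langle\phi,(1-G)\phi\rangle\le\frac{\log N}{2\lambda\sigma}\,|S|\le CN^{-1/6}\log N\;|S| .
\end{equation}

Since $H'$ is real symmetric and $H'\psi=\En(H')\psi$,
$$\langle\phi,H'\phi\rangle-\En(H')=-\sum_{\xi,\xi'}H'(\xi,\xi')\,\phi(\xi)\phi(\xi')\big[\cosh\big(\lambda T(\xi)-\lambda T(\xi')\big)-1\big].$$
Diagonal terms do not contribute. Neither do the terms of type P in the $A$ basis, because they preserve $B$. At most $4|S|$ terms of type E or B can change $T$, and a jump with label $m$ changes it by at most $4|m|$. Each shift has norm one, so by \eqref{subg} each of these terms contributes at most
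$$\sum_mq(m)\big(\cosh(4\lambda m)-1\big)\le e^{8\lambda^2\rho^2}-1\le CN^{-1/3}.$$
The terms of type W contribute at most $Ch\lambda^2|S|$ in total.

An operator $V_Y$ contributes only if $Y$ meets the support of a term in $S$. It changes $T$ by at most $2N|Y|$, and the matrix of the absolute values of its entries has norm at most $N^{|Y|}\|V_Y\|$. By \eqref{small}, the total contribution of $V$ is at most $|S|/N$ if $\varepsilon$ is small enough.

Combining these bounds with \eqref{gain}, we obtain
$$\En(H)\le\langle\phi,H'\phi\rangle-t\sum_{G\in S}\langle\phi,G\phi\rangle\le\En(H')-t|S|+CN^{-1/6}\log N\;|S| .$$
For large $N$ the last term is at most $\eta|S|$.\qed

\end{document}
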